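\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\title{On the bi-interpretability of arithmetic groups with the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\G{\Gamma}
\def\D{\Delta}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\m{\mathfrak{m}}
\def\wt{\widetilde}
\def\Qu{\mathsf{Q}}
\def\B{\mathsf{B}}
\DeclareMathOperator{\SL}{SL} \DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

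\begin{abstract}
We prove that a centreless arithmetic group of higher rank is bi-interpretable with the ring of integers, provided that the ambient group has a non-compact factor that is neither complex nor of type $\mathrm{SO}(2n+1,1)$, $\SL(n,\mathbb{H})$ or $E_{6(-26)}$. The proviso always holds in positive characteristic, where we deduce that every higher rank arithmetic group, uniform or not, is first-order rigid. The method recovers the field of definition from the ranks of centralisers.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group $\G$ is \emph{first-order rigid} if every finitely generated group with the same first-order theory is isomorphic to $\G$. It is \emph{quasi-finitely axiomatisable} (QFA) if a single sentence suffices for this. Both properties hold when $\G$ is \emph{bi-interpretable} with the ring $\Z$, which means, roughly, that each of $\G$ and $\Z$ can be definably reconstructed inside the other. Lattices of rank one tend to have none of these properties: Sela \cite{Sela} showed that a non-elementary torsion-free hyperbolic group $\G$ has the same theory as $\G\ast\Z$.

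The opposite is expected in higher rank. Avni, Lubotzky and Meiri \cite{ALM} proved first-order rigidity for non-uniform lattices in characteristic zero. They predicted it for all non-uniform lattices in positive characteristic, announcing many cases, and speculated that it holds for uniform lattices too. Avni and Meiri \cite{AM1} then conjectured that every irreducible lattice of higher rank is bi-interpretable with $\Z$. They proved this for centreless lattices in characteristic zero that are non-uniform, and for certain uniform ones of orthogonal type in at least nine variables. Further orthogonal groups are treated in \cite{AM2} under the Generalised Riemann Hypothesis, and Chevalley groups in \cite{ST,BG}. These proofs depend on unipotent elements or on techniques from the congruence subgroup problem. Neither is available for, say, the units of a division algebra of prime degree.

Let $k$ be a global field, let $S$ be a finite set of places containing the archimedean ones, and let $G$ be an absolutely simple adjoint $k$--group. Write $r_v$ for the $k_v$--rank of $G$, and suppose that $r=\sum_{v\in S}r_v\geq 2$. By a \emph{higher rank arithmetic group} we mean a group $\G$ with finite centre such that $\G/Z(\G)$ is an $S$--arithmetic subgroup of $G(k)$. This covers the $S$--arithmetic subgroups of the simply connected cover of $G$. By Margulis's arithmeticity theorem, it also covers all irreducible lattices in connected semisimple Lie groups of real rank at least two with finite centre and no compact factors.

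Call $v\in S$ \emph{visible} if some maximal $k_v$--torus of $G$ has $k_v$--rank less than $r_v$. A non-archimedean place with $r_v>0$ is always visible, and a complex place never is. A real place with $r_v>0$ is visible unless $G(k_v)$ has Lie algebra $\mathfrak{so}(2n+1,1)$, $\mathfrak{sl}(n,\mathbb{H})$ or $\mathfrak{e}_{6(-26)}$.

\begin{restatable}{theorem}{main}\label{t:main}
If $\G$ is a higher rank arithmetic group with a visible place, then $\G/Z(\G)$ is bi-interpretable with $\Z$.
\end{restatable}

Thus the centreless form of the Avni--Meiri conjecture holds without exception in positive characteristic, and it holds for all lattices in $\mathrm{PSL}(n,\R)$ with $n\geq3$. Remark \ref{r:limits} describes the cases that we do not reach. As a consequence we settle the positive characteristic problem of \cite{ALM}.

\begin{restatable}{theorem}{rigid}\label{t:rigid}
Every higher rank arithmetic group of positive characteristic is first-order rigid. In any characteristic, a higher rank arithmetic group with a visible place is QFA if it is centreless or finitely presented.
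\end{restatable}

Finite presentability is automatic in characteristic zero. So, for example, each lattice in $\SL(n,\R)$, $n\geq 3$, is singled out among finitely generated groups by one sentence.

Our plan loosely resembles the work of Bridson, McReynolds, Reid and Spitler on profinite rigidity \cite{BMRS1,BMRS2}. They show that the finite quotients of a suitable lattice remember its representations over local fields, reassemble the trace field and quaternion algebra from this local information, and use \emph{Galois rigidity} to map any group with the same finite quotients into the correct arithmetic group. We work with sentences in place of finite quotients, and the individual steps need different tools. The local information now comes from Dirichlet's unit theorem: the rank of a centraliser is a first-order invariant, and it records how the corresponding torus splits at a visible place $v$. From this we recover part of the representation $\G\to G(k_v)$, then a matrix algebra spanned by it, and then the scalars in that algebra. The outcome is the following statement, from which the other two are deduced.

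\begin{restatable}{theorem}{zariski}\label{t:zariski}
Let $\G<G(k)$ be a higher rank arithmetic group with a visible place. Then $Y\cap\G^n$ is definable in the group $\G$ for every $k$--closed subset $Y\subset G^n$.
\end{restatable}

Several smaller ideas are borrowed. Ranks of centralisers were used as abstract invariants of lattices by Prasad and Raghunathan \cite{PRag}. We perturb elements to make them proximal as in \cite{AMS}, and we control their tori by congruence conditions as in \cite{PRap}. The ratio set argument in Proposition \ref{p:field} is familiar from sum--product theory; compare \cite{EM}.

\section{Global fields and Galois rigidity}

\subsection{Interpretations}

Definable sets and interpretations may use parameters; see \cite[\S2]{AM1} for the definitions. We need two known results.

\begin{theorem}[\cite{Rob,Rum}; see also \cite{DP}]\label{t:rumely}
Every global field $k$ is bi-interpretable with $\Z$, and every recursively enumerable subset of $k^n$ is definable in $k$.
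\end{theorem}

\begin{theorem}[\cite{Kh}; see {\cite[\S2]{AKNS}}]\label{t:khelif}
Let $\G$ be generated by a finite tuple $\mathbf a$ and be bi-interpretable with $\Z$. There is a formula $\psi$ without parameters such that a tuple $\mathbf b$ in a finitely generated group $\Lambda$ satisfies $\psi$ if and only if $\mathbf a\mapsto\mathbf b$ extends to an isomorphism $\G\to\Lambda$.
\end{theorem}

\subsection{Recovering the field}

\begin{proposition}\label{p:field}
Let $\G<\GL(n,k)$ be finitely generated and of exponential growth. Suppose that every polynomial equation over $k$ in the entries of finitely many elements of $\G$ is definable in $\G$. Then $\G$ is bi-interpretable with $\Z$.
\end{proposition}

\begin{proof}
The entries of $\G$ lie in a ring $\O$ of $S'$--integers, for some finite non-empty set $S'$ containing the archimedean places. Put $\|x\|=\max_{v\in S'}|x|_v$, and for non-empty $X\subset\O$ let
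\[ \delta(X)=\limsup_{R\to\infty}\frac{\log\#\{x\in X:\|x\|\leq R\}}{\log R}. \]
Then $\delta(\O)<\infty$. Consider the sets $X=\lambda(\G^m)$, where $m\geq1$ and $\lambda$ is an $\O$--linear form in the entries, and let $\delta_0$ be the supremum of $\delta(X)$ over these sets. Entries grow at most exponentially with word length and $\G$ has exponential growth, so $\delta_0>0$. Choose $X=\lambda(\G^m)$ with $\delta(X)>\delta_0/2$.

Let $a,b\in\O$ with $b\neq0$. If $(x,y)\mapsto ax+by$ were injective on $X\times X$, we would have $\delta(aX+bX)\geq2\delta(X)>\delta_0$, which is impossible. So $ax+by=ax'+by'$ for two distinct pairs, and then $a/b=(y'-y)/(x-x')$. Hence every element of $k$ has the form
\[ \frac{\lambda(\mathbf g_1)-\lambda(\mathbf g_2)}{\lambda(\mathbf g_3)-\lambda(\mathbf g_4)},\qquad \mathbf g_i\in\G^m. \]
Equality, addition and multiplication of such fractions are polynomial conditions on the $\mathbf g_i$, so $k$ is interpreted in $\G$. For the same reason, the entries of an element of $\G$ are definable functions with values in this copy of $k$.

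Conversely, $\G\subset k^{n^2}$ is definable in $k$ by Theorem \ref{t:rumely}. The two composite interpretations are definably trivial, by means of the entries and the displayed fraction respectively. So $\G$ is bi-interpretable with $k$, and hence with $\Z$.
\end{proof}

\subsection{Galois rigidity}

In the sense of \cite{BMRS1,BMRS2}, a group is Galois rigid if its Zariski dense representations are just the Galois conjugates of a single one. Margulis's superrigidity theorem provides this in higher rank. If $\G<G(k)$ is a higher rank arithmetic group, then every homomorphism $\G\to G(k)$ with Zariski dense image has the form $\eta\circ\sigma$, for a unique field embedding $\sigma\colon k\to k$ and special isogeny $\eta\colon{}^\sigma G\to G$ \cite[Ch.~VIII, Thm C]{Mar}.

\begin{lemma}\label{l:out}
The outer automorphism group of such a group $\G$ is finite.
\end{lemma}

\begin{proof}
Applying the above to an automorphism and its inverse shows that $\sigma$ and $\eta$ are isomorphisms. Since $\mathrm{Aut}(k)$ and $\mathrm{Out}(G)$ are finite, a subgroup of finite index in $\mathrm{Aut}(\G)$ is induced by the normaliser of $\G$ in $G(k)$. This normaliser is discrete in $\prod_{v\in S}G(k_v)$, so it contains the lattice $\G$ with finite index.
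\end{proof}

\section{Centralisers in arithmetic groups}\label{s:cent}

In this section and in \S\ref{s:limits}, $\G<G(k)$ is a higher rank arithmetic group with a visible place $v_0$. It is finitely generated and Zariski dense \cite{Mar}. Let $\pi\colon\wt G\to G$ be the simply connected cover, and let $\wt\G<\wt G(k)$ be an $S$--arithmetic subgroup with $\pi(\wt\G)\subset\G$. Using strong approximation \cite{PR,Pra}, we fix a place $u\notin S$ such that $G$ has a split model over $\O_u$, $\G\subset G(\O_u)$, and $\wt\G$ is dense in $\wt G(\O_u)$.

\subsection{Ranks of centralisers}

An element $y\in G$ is \emph{strongly regular} if its centraliser is a maximal torus $T_y$. Such elements form a dense Zariski open set. A maximal $k_v$--torus is \emph{maximally split} if its $k_v$--rank is $r_v$.

\begin{lemma}\label{l:D}
There is a definable set $D\subset\G$ such that a strongly regular $y\in\G$ lies in $D$ if and only if $T_y$ is anisotropic over $k$ and maximally split at every $v\in S$.
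\end{lemma}

\begin{proof}
The centraliser $C_\G(y)=\G\cap T_y$ is a finitely generated abelian group of rank
\[ \sum_{v\in S}\rk_{k_v}T_y-\rk_kT_y. \]
This is Dirichlet's theorem for tori \cite[\S5.4]{PR}; in any characteristic it follows from the $S$--unit theorem for a splitting field by taking Galois invariants. So the stated conditions say that the rank is at least $r$. Since $G(\O_u)$ is virtually pro-$p$, there is a prime $\ell$ for which $\G$ has no $\ell$--torsion. Let $D$ consist of those $y$ for which there are $h_1,\dots,h_r\in C_\G(y)$ such that no product $h_1^{n_1}\cdots h_r^{n_r}$, with $0\leq n_i<\ell$ not all zero, is an $\ell$-th power in $C_\G(y)$.
\end{proof}

\subsection{Proximal elements}

An endomorphism of a vector space over a local field is \emph{proximal} if it has a simple eigenvalue that is larger in modulus than all the others. This is an open condition, and it holds for a map of rank one with non-zero trace.

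Let $S_0=\{v\in S:r_v>0\}$. For $v\in S_0$ choose a maximal $k_v$--split torus $A_v$ and a set $\Pi_v$ of simple restricted roots. Let $\Pi$ be the disjoint union of the $\Pi_v$, so that $|\Pi|=r$. For each $\beta\in\Pi_v$ there is an absolutely irreducible $k_v$--representation $\rho_\beta\colon G\to\GL(V_\beta)$ whose highest restricted weight $\chi_\beta$ has multiplicity one and is orthogonal to all simple roots except $\beta$ \cite{Tits}, \cite[\S2]{Ben}. The $G(k_v)$--orbit $\mathcal F_\beta$ of the highest weight line is compact. Let $e_\beta$ be the projection to this line along the other weight spaces.

\begin{lemma}\label{l:prox}
Let $v\in S_0$ and let $y\in G(k_v)$ be strongly regular.
\begin{enumerate}
\item If $\rho_\beta(y)$ is proximal for all $\beta\in\Pi_v$, then $T_y$ is maximally split.
\item If $T_y$ is maximally split and $\beta\in\Pi_v$, then $\rho_\beta(y)$ has an eigenline in $\mathcal F_\beta$ whose eigenvalue has maximal modulus.
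\end{enumerate}
\end{lemma}

\begin{proof}
The form $\chi\mapsto\log|\chi(y)|$ on the characters of $T_y$ is Galois invariant, so it is a real cocharacter $\nu$ of the split part of $T_y$. After conjugating in $G(k_v)$, we may assume that this split part lies in $A_v$ and that $\nu$ is dominant. If $\langle\beta,\nu\rangle=0$, then $\chi_\beta$ and its reflection in $\beta$ both give eigenvalues of maximal modulus. So in case (1), $\nu$ has the same centraliser as $A_v$, whence $A_v\subset T_y$. In case (2), $y$ commutes with $A_v$ and so preserves the highest weight line.
\end{proof}

Put $\mathbf G=\prod_{v\in S_0}\wt G(k_v)$.

\begin{lemma}\label{l:mix}
Let $a,g_1,g_2\in\mathbf G$, where $a^j\to\infty$, and let $\U\subset\wt G(\O_u)$ be open and non-empty. Then there are elements $\gamma_n=o_na^{j_n}o_n'$ of $\wt\G\cap\U$ with $o_n\to g_1$, $o_n'\to g_2$ and $j_n\to\infty$.
\end{lemma}

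\begin{proof}
The set $\wt\G\cap\U$ contains a coset $\G'\gamma$ of a subgroup of finite index. By strong approximation, each factor of $\mathbf G$ acts ergodically on $\mathbf G/\G'$, so $\mathbf G$ is mixing by the Howe--Moore theorem \cite{HM}. Hence $\G'$ meets $O_1a^jO_2$ for all large $j$, whenever $O_1$ and $O_2$ are neighbourhoods of $g_1$ and $g_2\gamma^{-1}$.
\end{proof}

Let $E\subset G(k_u)$ be the open set of strongly regular elements whose centraliser is anisotropic over $k_u$.

\begin{lemma}\label{l:E}
For each $x\in G(\O_u)$ there is $g\in\wt G(\O_u)$ with $x\pi(g)\in E$.
\end{lemma}

\begin{proof}
Let $T'$ be an unramified maximal $\O_u$--torus of Coxeter type; it is anisotropic over $k_u$. The multiplication map $T'\ltimes\wt G\to G$ is surjective, and its kernel is isomorphic to the torus $\wt T'=\pi^{-1}(T')$. By Lang's theorem and Hensel's lemma it is surjective on $\O_u$--points. So $x\pi(\wt G(\O_u))$ contains a coset of $\pi(\wt T'(\O_u))$ in $T'(\O_u)$. This coset is Zariski dense in $T'$, so it meets $E$.
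\end{proof}

Apply Lemma \ref{l:mix} with $g_1=g_2=1$, with $\pi(\U)\subset E$, and with $\pi(a)\in\prod A_v$ satisfying $|\beta(a)|>1$ for all $\beta$. We obtain $y\in\G\cap E$ that is proximal in every $V_\beta$. Put
\[ T=T_y,\qquad H=C_\G(y)=\G\cap T. \]
Then $H$ is definable, and it is cocompact in $\prod_{v\in S_0}T(k_v)$ because $T$ is anisotropic over $k$. By Lemma \ref{l:prox} we may assume from now on that $A_v\subset T$ for all $v\in S_0$.

\subsection{A group of rank one}\label{ss:M}

Put $F=k_{v_0}$. Each $\alpha\in\Pi_{v_0}$ determines an adjoint $F$--simple group $M$ of rank one, namely the isotropic factor in the adjoint group of the Levi subgroup with simple root $\alpha$. We choose $\alpha$ so that $M$ has an anisotropic maximal torus. If $F$ is non-archimedean, any $\alpha$ will do \cite[\S2.4]{DeB}. If $F=\R$, visibility implies that a maximally split Cartan subgroup has a real root. We may assume that this root restricts to a multiple of a simple root $\alpha$, and its Cayley transform gives the required torus \cite[\S VI.7]{Kn}.

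Let $A_M\subset M$ be the image of $A_{v_0}$, and let $M^+\subset M(F)$ be the image of the $F$--points of the simply connected cover $\wt M$. Then $M^+$ is Zariski dense, and $M(F)/M^+$ has finite exponent.

Write $V=V_\alpha$, and suppress $\rho_\alpha$ from the notation. Let $V_0$ be the sum of the weight spaces for the weights $\chi_\alpha-n\alpha$, let $V_1$ be the sum of the others, and let $e$ be the projection to $V_0$ along $V_1$. Let $P=LU$ be the standard parabolic subgroup over $F$ whose Levi subgroup $L$ has as simple roots $\alpha$ and those orthogonal to $\alpha$. Let $U^-$ be opposite to $U$. (If $r_{v_0}=1$, then $V_0=V$ and $P=M=G$.) Highest weight theory and the Bruhat decomposition give the following facts.
\begin{itemize}
\item We have $qe=e=ep$ for $q\in U$ and $p\in U^-$, and $L$ commutes with $e$.
\item The $L$--module $V_0$ is absolutely irreducible. The action of $L$ on $\PP(V_0)$ factors through $M$, and $M(F)$ embeds as a closed subgroup of $\PGL(V_0)$.
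\item For $g\in G(F)$, the map $ege$ is invertible on $V_0$ if and only if $g$ lies in $\Omega=U^-LU$. Its class is then $c(g)$, where $c\colon\Omega\to L\to M$ is the projection.
\item The compact set $\Sigma=\mathcal F_\alpha\cap\PP(V_0)$ is the set of $F$--points of the flag variety of $M$. The group $M(F)$ acts faithfully on it, and $M^+$ acts transitively.
\end{itemize}

Let $\PP$ be the compact projective space of $\End(V)$, and write $[g]\in\PP$ for the class of $g\in G(F)$. Multiplication in $\PP$ is defined and continuous wherever the product is non-zero. We regard $M(F)$ as a subset of $\PP$, extending maps by zero on $V_1$, so that the identity of $M$ is $e$. Put $\D=\G\cap\Omega$, and note that $c(hgh')=c(h)c(g)c(h')$ for $g\in\D$ and $h,h'\in H$.

Fix $a\in\mathbf G$, with $\pi(a)\in\prod A_v$, such that $\alpha(a)=1$ and $|\beta(a)|>1$ for all $\beta\in\Pi\smallsetminus\{\alpha\}$. Since $r\geq2$, we have $a^j\to\infty$; this is where higher rank is used. Projectively, $\rho_\alpha(a^j)\to e$ and $\rho_\beta(a^j)\to e_\beta$ for $\beta\neq\alpha$.

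\begin{lemma}\label{l:dense}
There is a sequence $h\in H$ with $[h]\to e$. The closure $M_1$ of $c(\D)$ in $M(F)$ is a subgroup containing $M^+$, and every element of $M_1$ is a limit of points $[\gamma]$ with $\gamma\in\G$.
\end{lemma}

\begin{proof}
Since $H$ is cocompact, large powers of $\pi(a)$ come arbitrarily close to $H$. This gives the sequence. Let $M_1'$ be the closed semigroup of elements of $M(F)$ that are limits of points $[\gamma]$. If $[\gamma]\to m\in M(F)$, then eventually $\gamma\in\D$, and $c(\gamma)\to m$. If $g\in\D$, then $[hgh]\to c(g)$. So $M_1'=M_1$. It contains $M^+$ by Lemma \ref{l:mix}, and it is a group because $M(F)/M^+$ has finite exponent.
\end{proof}

Call $m\in M(F)$ \emph{elliptic} if it fixes no point of $\Sigma$. This is an open condition. Strongly regular elements of an anisotropic maximal torus lie in no proper parabolic $F$--subgroup, so $M^+$ contains elliptic elements.

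\begin{lemma}\label{l:ell}
Let $w\in\End(V_0)$ be a non-scalar map whose projective class is a limit of elements of $M(F)$. Then $mw$ is proximal for some elliptic $m\in M^+$.
\end{lemma}

\begin{proof}
Let $v_+,v_-\in V_0$ span the highest and lowest weight lines, and let $v_\pm^*$ be the corresponding coordinates. By the Bruhat decomposition, $[v_\pm]$ is the only point of $\Sigma$ at which $v_\mp^*$ vanishes. So $v_+^*(m_0v_-)\neq0$ for elliptic $m_0\in M^+$, and conjugates of $m_0$ by elements of $A_M\cap M^+$ converge projectively to $n=v_+\otimes v_-^*$. Thus $xnx^{-1}$ is a limit of elliptic elements of $M^+$ for every $x\in M^+$. It therefore suffices to find $x$ such that
\[ \mathrm{tr}(xnx^{-1}w)=v_-^*(x^{-1}wxv_+)\neq0. \]
If $w\in M(F)$, choose $x$ so that $w$ moves $x[v_+]$. Otherwise $w=v\otimes v^*$ has rank one, by the Cartan decomposition. The trace is then $v_-^*(x^{-1}v)\,v^*(xv_+)$, and neither factor vanishes identically on the connected group $\wt M$, because $V_0$ is irreducible.
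\end{proof}

\subsection{Definable neighbourhoods}

We call $N\subset\G$ a \emph{neighbourhood} if it contains all $\gamma\in\G$ with $[\gamma]$ sufficiently close to $e$.

\begin{proposition}\label{p:nbhd}
Every neighbourhood contains a definable neighbourhood.
\end{proposition}

\begin{proof}
Call a finite set $\Phi\subset\D$ a \emph{test} if $c(g)$ is elliptic for all $g\in\Phi$ and, for each $x\in\G$, some element of $x\Phi$ is strongly regular. Consider the definable set
\[ N_\Phi=\{x\in\G:xg\notin D\text{ for some }g\in\Phi\}. \]
We claim that it is a neighbourhood. If not, there are $g\in\Phi$ and a sequence $[x_n]\to e$ such that each $x_ng$ is strongly regular and lies in $D$. After rescaling, $x_ng\to eg$, which has positive spectral radius. By Lemma \ref{l:prox}(2) and compactness, $eg$ has an eigenline in $\mathcal F_\alpha$ with non-zero eigenvalue. This line lies in $V_0$, so it is a point of $\Sigma$ fixed by $c(g)$, a contradiction.

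Now suppose that some neighbourhood contains no finite intersection of the sets $N_\Phi$. Then there is an ultrafilter $\omega$ on $\G$ containing its complement and all the $N_\Phi$. Let $z_\beta\neq0$ represent the projective limit of $\rho_\beta(x)$ along $\omega$, and let $x_u$ be the limit of $x$ in $G(\O_u)$. The map $z=z_\alpha$ is not proportional to $e$. We shall construct a test $\Phi$ with $N_\Phi\notin\omega$.

\smallskip
\emph{Step 1: there are $p\in U^-(F)$ and $q\in U(F)$ such that $w=eqzpe$ is not scalar on $V_0$.} Otherwise
\[ eqzpe=\lambda(q,p)\,(eqe)(epe)\qquad\text{for all }p,q\in\Omega(F), \]
where the rational function $\lambda$ is invariant under right multiplication of $p$ by $P$. Evaluating on $v_+$ shows that $\lambda$ is also invariant under right multiplication of $p$ by the stabiliser of $[v_+]$. These two parabolic subgroups generate $G$, so $\lambda$ is independent of $p$. By symmetry it is independent of $q$. Then $eq(z-\lambda e)pe=0$ identically, and Burnside's theorem gives $z=\lambda e$, a contradiction.

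\smallskip
\emph{Step 2: there are $g_1,g_2\in\mathbf G$ such that $eg_1eg_2e$ is an elliptic element of $M(F)$, and the maps $zg_1eg_2$ and $z_\beta\rho_\beta(g_1)e_\beta\rho_\beta(g_2)$, for $\beta\neq\alpha$, are all proximal.} The class of $w$ is a limit of classes of maps $ege$ with $g\in G(F)$, and hence of elements of $M(F)$. Take $m$ as in Lemma \ref{l:ell}, and at $v_0$ let $g_1$ and $g_2$ be lifts of $pm$ and $q$. Then $eg_1eg_2e=m$, and $zg_1eg_2$ has the same non-zero eigenvalues as $mw$, with multiplicities. So the two conditions involving $\alpha$ hold on a non-empty open subset of $\mathbf G^2$. For $\beta\neq\alpha$ we need only a non-zero trace. By Burnside's theorem this is a non-empty Zariski open condition, so all the conditions can be met together.

\smallskip
\emph{Step 3.} By Lemma \ref{l:E}, the open set $\U=\{g\in\wt G(\O_u):x_u\pi(g)\in E\}$ is non-empty, and hence Zariski dense. By compactness there are non-empty open sets $\U_1,\dots,\U_n\subset\U$ such that, for each $x\in G(\O_u)$, one of the sets $x\pi(\U_i)$ consists of strongly regular elements. For each $i$, Lemma \ref{l:mix} and Step 2 provide $g\in\pi(\wt\G\cap\U_i)$ such that $g\in\D$, the element $c(g)$ is elliptic, and $z_\beta\rho_\beta(g)$ is proximal for every $\beta\in\Pi$. These $n$ elements form a test $\Phi$.

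For $\omega$--almost all $x$ and all $g\in\Phi$, the element $xg$ lies in $E$ and is proximal in every $V_\beta$. So $xg\in D$ by Lemmas \ref{l:D} and \ref{l:prox}(1). Thus $N_\Phi\notin\omega$.
\end{proof}

\section{Bi-interpretability and rigidity}

Here we deduce the first two theorems from Theorem \ref{t:zariski}, whose proof occupies \S\ref{s:limits}.

\main*

\begin{proof}
We may assume that $\G<G(k)$. Embed $G$ in some $\GL(n)$ over $k$. The group $\G$ is finitely generated and Zariski dense, so it has exponential growth by the Tits alternative. Theorem \ref{t:zariski} supplies the remaining hypothesis of Proposition \ref{p:field}.
\end{proof}

\begin{corollary}
The theory of $\G$ is undecidable, and every finitely generated subgroup of $\G/Z(\G)$ is definable in $\G/Z(\G)$.
\end{corollary}

\begin{remark}\label{r:limits}
If no place is visible, then all anisotropic maximal tori have unit groups of the same rank, and our argument does not start. In view of \cite{AM1}, the centreless cases left open are uniform lattices in groups all of whose non-compact factors are complex or of one of the three real types listed in the introduction. Cocompact lattices in $\mathrm{PSL}(3,\mathbb C)$ are examples. Nor do we prove that $\G$ itself is bi-interpretable with $\Z$ when $Z(\G)\neq1$. Avni and Meiri relate that question to word width \cite[\S1]{AM1}.
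\end{remark}

\subsection{Rigidity for central extensions}

The weaker properties do pass from $\G/Z(\G)$ to $\G$, with the help of Galois rigidity.

\rigid*

\begin{proof}
In positive characteristic every place in $S_0$ is visible, so Theorem \ref{t:main} applies throughout. Put $\overline\G=\G/Z(\G)$, and take $\psi$ as in Theorem \ref{t:khelif} for a generating tuple of $\overline\G$. Let $\Psi(\mathbf x,\mathbf z)$ say that $\mathbf z$ lists the centre without repetition and that $\mathbf x$ satisfies $\psi$ modulo the centre; the length of $\mathbf z$ is $|Z(\G)|$. A solution of $\Psi$ in a finitely generated group generates that group. Moreover, a homomorphism between finitely generated groups that carries one solution to another is an isomorphism, since it is bijective on the centres and on the central quotients.

Let $\Lambda$ be finitely generated and elementarily equivalent to $\G$, and choose a solution of $\Psi$ in $\Lambda$. Every finite set of relations that it satisfies is also satisfied by some solution in $\G$. By Lemma \ref{l:out}, the solutions in $\G$ fall into finitely many conjugacy classes, so one of them satisfies all the relations. This gives an isomorphism $\Lambda\to\G$.

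If $\G$ is centreless, it is QFA by Theorem \ref{t:khelif}. If $\G$ is finitely presented, take a finite presentation on a solution of $\Psi$. The required sentence asserts that some solution of $\Psi$ satisfies these relations.
\end{proof}

\section{Polynomial equations from limits}\label{s:limits}

\zariski*

We shall use Proposition \ref{p:nbhd} to express the topology and multiplication of $M_1$ by formulas in $\G$. Differentiating word maps then gives access to addition in the algebra spanned by $\Ad(M_1)$. This takes three lemmas.

\subsection{Three lemmas}

Let $\m$ be the Lie algebra of $M$ over $F$. Since $M$ is adjoint, $\Ad$ is a closed immersion. Fix a norm on $\End(\m)$ and put $d(x)=\|\Ad x-1\|$ for $x\in M(F)$. For $t\in H$, let $|\alpha(t)|$ be the modulus at $t$ of any root of $T$ restricting to $\alpha$, and put
\[ s(t)=\min\{|\alpha(t)|,\,|\alpha(t)|^{-1}\}. \]
Then $s(t^n)=s(t)^n$ for $n\geq1$, and $\inf s=0$ because $H$ is cocompact.

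\begin{lemma}\label{l:balls}
There are $q_1,\dots,q_n\in\D$ with the following property. Given a neighbourhood $B$ of the identity in $M(F)$ and a compact set $B'$, there is a constant $C$ such that, for all $t\in H$ and $x\in M(F)$, the elements $x_{j,\pm}=c(q_jt^{\pm1})^{-1}\,x\,c(q_jt^{\pm1})$ satisfy
\[ d(x)\leq s(t)^4/C\ \Rightarrow\ \text{all }x_{j,\pm}\in B,\qquad
\text{all }x_{j,\pm}\in B'\ \Rightarrow\ d(x)\leq Cs(t). \]
\end{lemma}

\begin{proof}
The weights of $A_M$ on $\End(\m)$ are of the form $i\alpha$ with $|i|\leq4$. Since $T(F)/A_{v_0}(F)$ is compact, conjugation by $c(t)$ scales norms in the $i$-th weight space by $|\alpha(t)|^i$, up to a bounded factor. This gives the first implication.

Let $\mathcal Z$ be the zero weight space. The conjugates of $A_M$ generate $M$, and $c(\D)$ is Zariski dense. So finitely many conjugates of $\mathcal Z$, by elements $\Ad c(q_j)$, intersect in the commutant $\mathcal C$ of $\Ad M$. If all $x_{j,\pm}$ lie in $B'$, then $\Ad x$ is bounded and lies within $O(s(t))$ of each of these conjugates. Hence it lies within $O(s(t))$ of $\mathcal C$. The scheme-theoretic centre of $M$ is trivial, so $\Ad M(F)\cap\mathcal C=\{1\}$ and $\mathrm{ad}(\m)\cap\mathcal C=0$. Therefore the distance from $\Ad x$ to $\mathcal C$ is comparable to $d(x)$ on compact subsets of $M(F)$.
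\end{proof}

Say that a relation $R$ on $\D^n$ \emph{approximates} a map $w\colon\D^n\to M(F)$ if there are a neighbourhood $B$ of the identity and a compact set $B'$ such that
\[ w(\mathbf g)\in B\ \Rightarrow\ R(\mathbf g)\ \Rightarrow\ w(\mathbf g)\in B'. \]

\begin{lemma}\label{l:words}
The set $\D$ is definable. For every group word $w$ in $c(g_1),\dots,c(g_n)$ there are a definable relation $\B_t(w)$, in the variables $t\in H$ and $g_i\in\D$, and a constant $C$ such that
\begin{equation}\label{e:B}
d(w)\leq s(t)^4/C\ \Rightarrow\ \B_t(w)\ \Rightarrow\ d(w)\leq Cs(t).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{p:nbhd} there is a definable neighbourhood $N'$ such that $eze$ is invertible on $V_0$ for all $z$ in the closure of $[N']$. The classes of these maps $eze$ form a compact subset of $\PGL(V_0)$. Choose an open set $\mathcal N'\ni e$ in $\PP$ such that $[\gamma]\in\mathcal N'$ implies $\gamma\in N'$. Then choose a definable neighbourhood $N\subset N'$ so small that the closure $\mathcal K$ of $c(N)$ satisfies $\mathcal K^{-1}\mathcal K\subset\mathcal N'$.

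\smallskip
\emph{Step 1: a first limit quantifier.} For $h\in H$ put $\varepsilon(h)=\|h|_{V_1}\|/\|h|_{V_0}\|$. For a formula $\phi(h)$, let $\Qu h\,\phi(h)$ abbreviate
\[ \forall p\in H\cap N\ \ \exists h\in H\cap N\ \ \big(p^{-1}h\in N'\wedge\phi(h)\big). \]
We claim that this holds if and only if $\phi$ holds along a sequence in $H\cap N$ for which $[h]$ converges to some $\tau\in\mathcal K$. Given such a sequence, $[p^{-1}h]\to c(p)^{-1}\tau\in\mathcal N'$, so the formula holds. Conversely, $\varepsilon$ is bounded on $H\cap N'$, and $\varepsilon(hh')=O(\varepsilon(h)\varepsilon(h'))$ there. So letting $[p]\to e$ produces witnesses with $\varepsilon(h)\to0$, and a subsequence converges to a point of $\mathcal K$.

\smallskip
\emph{Step 2: the set $\D$.} We claim that $g\in\D$ if and only if
\[ \exists t\in H\ \ \exists\gamma\in\G\ \ \Qu h\ (tgh\gamma\in N). \]
If $g\in\D$, use Lemma \ref{l:dense} to take $[t]$ near $e$ and $[\gamma]$ near $c(g)^{-1}$. Then $tge\gamma$ is near $e$ in $\PP$, and we let $[h]\to e$. Conversely, the formula places $tg\tau\gamma$ in the closure of $[N]$ for some $\tau\in\mathcal K$; this product is non-zero because $t$, $g$ and $\gamma$ are invertible on $V$. Hence $etg\tau\gamma e$ is invertible on $V_0$, and so is its factor $ege$.

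\smallskip
\emph{Step 3: an exact limit quantifier.} For $g,g'\in\D$, let $R(g,g')$ be
\[ \exists\gamma\in\G\ \ \Qu h\ (\gamma hgh\in N\wedge\gamma hg'h\in N). \]
This approximates $c(g)^{-1}c(g')$. Indeed, if that element is near the identity, take $[\gamma]$ near $c(g)^{-1}$ and let $[h]\to e$. Conversely, $R$ implies that $(e\gamma e)\tau c(g)\tau$ and $(e\gamma e)\tau c(g')\tau$ lie in a fixed compact subset of $\PGL(V_0)$, for some $\tau\in\mathcal K$. So $c(g)^{-1}c(g')$ is uniformly bounded.

Let $H_t$ be the set of $h\in H$ satisfying $R(q_jt^{\pm1},hq_jt^{\pm1})$ for all $j$ and both signs. By Lemma \ref{l:balls}, the sets $H_t$ form a base for the filter ``$c(h)\to e$'' on $H$. Hence the formula
\[ \Qu^*h\,\phi(h):\qquad\forall t\in H\ \ \Qu h\ (h\in H_t\wedge\phi(h)) \]
holds if and only if $\phi$ holds along a sequence in $H$ with $[h]\to e$.

\smallskip
\emph{Step 4: words.} For a positive word $w=c(g_1)\cdots c(g_n)$, put $w(h)=hg_1hg_2\cdots hg_nh$. Then $[w(h)]\to w$ as $[h]\to e$. So $\Qu^*h\,(w(h)\in N)$ approximates $w$. For positive words $w$ and $w'$, the argument used for $R$ shows that
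\[ \exists\gamma\in\G\ \ \Qu^*h\ (\gamma w(h)\in N\wedge\gamma w'(h)\in N) \]
approximates $w^{-1}w'$. Applying this to the pairs $c(q_jt^{\pm1})$ and $w\,c(q_jt^{\pm1})$, and using Lemma \ref{l:balls}, we obtain $\B_t(w)$ for positive $w$.

For a general word $w$, let $w^+$ be the positive word obtained by replacing each $c(g_i)^{-1}$ by a new letter $c(g_i')$, and let $R^+$ approximate $w^+$. Since $c(\D)$ is dense in the group $M_1$, the formula
\[ \forall t\in H\ \ \exists g_1',\dots,g_n'\in\D\ \ \Big(R^+\wedge\bigwedge_i\B_t\big(c(g_i)c(g_i')\big)\Big) \]
approximates $w$. Applying this to the conjugates $w_{j,\pm}$ of Lemma \ref{l:balls} gives $\B_t(w)$.
\end{proof}

\begin{lemma}\label{l:nil}
Let $w_1,\dots,w_m$ be group words in $c(g_1),\dots,c(g_n)$, and let $\epsilon_1,\dots,\epsilon_m$ be integers whose sum is zero in $F$. The set of $(g_1,\dots,g_n)\in\D^n$ for which $\Xi=\sum_j\epsilon_j\Ad w_j$ is nilpotent on $\m$ is definable.
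\end{lemma}

\begin{proof}
The analytic map $x\mapsto\prod_jw_jx^{\epsilon_j}w_j^{-1}$ on $M(F)$ fixes the identity and has derivative $\Xi$ there. Let $f$ be its iterate of order $5\dim M$, which is again a word map. We claim that $\Xi$ is nilpotent if and only if
\[ \exists t_0\in H\ \ \forall t\in H\ \ \forall g\in\D\ \ \Big(\B_{t_0}(c(g))\wedge\B_t(c(g))\ \rightarrow\ \B_{t^5}\big(f(c(g))\big)\Big). \]
Take one constant $C$ for which \eqref{e:B} holds for both of the words involved.

If $\Xi$ is nilpotent, the iterate of order $\dim M$ has zero derivative, so $d(f(x))\leq C'd(x)^{32}$ near the identity. When $s(t_0)$ is small enough, the hypothesis of the implication gives
\[ d(f(c(g)))\leq C'(Cs(t_0))^{12}(Cs(t))^{20}\leq s(t^5)^4/C, \]
and the conclusion follows.

Suppose that $\Xi$ is not nilpotent. Let $\m^+\subset\m$ be the image of the Lie algebra of $\wt M$. It contains all the root spaces, so $M$ acts trivially on $\m/\m^+$, and $\Xi$ acts there as zero. Hence $\Xi$ is not nilpotent on $\m^+$. So there is an analytic curve $x(\xi)$ in $M^+$ through the identity such that $d(x(\xi))$ and $d(f(x(\xi)))$ are both comparable to $|\xi|$ for small $\xi\in F$. Given $t_0$, take $t$ with $s(t)$ very small, and take $|\xi|$ comparable to $s(t)^4$ with $d(x(\xi))<s(t)^4/C$. Then $d(f(x(\xi)))>Cs(t)^5$. These strict inequalities persist when $x(\xi)$ is replaced by a nearby point $c(g)$, so the implication fails for $t$ and $g$.
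\end{proof}

\subsection{Proof of Theorem \ref{t:zariski}}

We first extract one scalar function from $\Ad\circ c$. Let $W_1,\dots,W_m$ be the composition factors of the $M$--module $\m\otimes\overline F$, and let $n_0$ be the largest of their dimensions. Then $n_0\geq2$, as $M$ is not solvable. There is a multilinear \emph{central polynomial} for $n_0\times n_0$ matrices \cite[\S1.4]{Row}: it has integer coefficients, its values on such matrices over any field are scalar and not all zero, and it vanishes on smaller matrices.

Let $\mathcal R$ be the ring, without identity, generated by the values of this polynomial on tuples from $\Ad c(\D)$. Each element of $\mathcal R$ acts on each $W_i$ as a scalar. Its \emph{support} is the set of $i$ for which this scalar is non-zero. Some supports are non-empty, by Burnside's theorem and the Zariski density of $c(\D)$. Choose $b\in\mathcal R$ with minimal non-empty support, and choose $i$ in this support, so that $\dim W_i=n_0$. By minimality,
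\begin{equation}\label{e:zero}
x\in\mathcal R+\Z\ \text{ acts as zero on }W_i\iff bx\text{ is nilpotent}.
\end{equation}

Fix all but the first argument of the central polynomial in $\Ad c(\D)$, in such a way that the resulting linear form on $\End(W_i)$ is non-zero. Let $\varphi(g)$ be the value of this form at $c(g)$. Then $\varphi$ is a regular function on $\Omega$, and it is non-constant because $W_i$ is irreducible and non-trivial. Since $T$ is defined over $k$, both $\Omega$ and $\varphi$ are defined over a finite extension $K$ of $k$.

By \eqref{e:zero} and Lemma \ref{l:nil}, every polynomial equation with integer coefficients in $\varphi(g_1),\dots,\varphi(g_n)$ is definable on $\D^n$. The coefficients $\epsilon_j$ that occur do sum to zero, because the central polynomial vanishes on $1\times1$ matrices. Using parameters, we may allow coefficients in the field $K_0$ generated by $\varphi(\D)$. This field is infinite, so $[K:K_0]<\infty$. Expanding in a basis of $K$ over $K_0$, we may therefore allow coefficients in $K$.

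Extend $\varphi$ to $G$ by giving it the value $\infty$ outside $\Omega$. Let $\gamma\neq\gamma'$ be points of $G(\overline k)$. The conjugates of $\gamma'\gamma^{-1}$ generate the simple group $G(\overline k)$, so they cannot all leave $\varphi$ invariant under left translation. Since $\G$ is Zariski dense, there are $p,q\in\G$ such that $\varphi(p\gamma q)$ and $\varphi(p\gamma'q)$ are finite and distinct. This condition on $(\gamma,\gamma')$ is Zariski open, so finitely many pairs $(p_j,q_j)$ serve for all $\gamma\neq\gamma'$. Hence the map
\[ \Theta(\gamma)=\big(\varphi(p_j\gamma q_j)\big)_j \]
is injective on $G(\overline k)$.

Finally, let $Y\subset G^n$ be $k$--closed. A tuple lies in $Y$ if and only if its image under $\Theta$ lies in $\Theta(Y(\overline k))$. By quantifier elimination in $\overline k$, the latter condition is a Boolean combination of conditions $p_j\gamma_lq_j\in\Omega$ and of polynomial equations over $K$ in the finite values $\varphi(p_j\gamma_lq_j)$. On $\G^n$ each of these is definable, by Lemma \ref{l:words} and what we have just shown. \qed

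\end{document}
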